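\documentclass{amsart}
\usepackage{amsmath,amssymb,mathtools,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Lip}{\mathrm{Lip}}

\begin{document}

\title[Sharp scale inequalities]{Sharp Scale Inequalities for Noncommutative $L_1$ Spaces and Unitary Ideals}
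\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the predual of every von Neumann algebra has metric cotype $2$ at the optimal scale $m\asymp\sqrt n$, and that every unitary ideal of Rademacher cotype $q$ has metric cotype $q$ at the optimal scale $m\asymp n^{1/q}$. Both inequalities hold for all moments $p\geq1$. They extend the theorem of Jiao, Luo, and Wu for the trace class $S_1$, and the first lowers their coefficient $3\sqrt{70}\,m+6\sqrt n$ to $6m+3\sqrt n$. For preduals we prove a stronger statement: a suitable nonlinear barycenter satisfies the martingale cotype $2$ inequality. It follows that every noncommutative $L_1$ space has metric Markov cotype $2$. In particular, Lipschitz maps from subsets of Hilbert space into $S_1$ extend to the whole space with a universal loss in the Lipschitz constant.
\end{abstract}

\subjclass[2020]{Primary 46B07, 46B85; Secondary 47B10, 46L52}
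\keywords{Metric cotype, metric Markov cotype, unitary ideal, noncommutative $L_1$ space, Lipschitz extension}

\maketitle

\section{Introduction}

Rademacher cotype measures how far a Banach space is from containing the spaces $\ell_\infty^n$ uniformly. For $2\leq q<\infty$, a Banach space $X$ has \emph{cotype} $q$ if, for some constant $C$,
\[
\Big(\sum_{j=1}^n\|x_j\|^q\Big)^{1/q}\leq C\Big(\E_\delta\Big\|\sum_{j=1}^n\delta_jx_j\Big\|^q\Big)^{1/q}
\]
for all $n$ and all $x_1,\ldots,x_n\in X$. Here the $\delta_j$ are independent random signs, and the best $C$ is written $C_q(X)$.

The Ribe program seeks to express such local properties through distances alone. For cotype this was achieved by Mendel and Naor \cite{MN}. Given an even $m$, a mapping $f:\Z_m^n\to X$, and $1\leq p<\infty$, put
\begin{align*}
\cL_p(f)&=\Big(\sum_{j=1}^n\E_x\big\|f(x+\tfrac m2e_j)-f(x)\big\|^p\Big)^{1/p},\\
\cE_p(f)&=\big(\E_{x,\varepsilon}\|f(x+\varepsilon)-f(x)\|^p\big)^{1/p},
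\end{align*}
where $(x,\varepsilon)$ is uniform on $\Z_m^n\times\{-1,0,1\}^n$.

\begin{definition}[Mendel--Naor]
For $1\leq p\leq q$ and $\Gamma>0$, the scaling parameter $m_q^{(p)}(X;n,\Gamma)$ is the infimum of the positive even $m$ such that
\[
\cL_p(f)\leq\Gamma m\,n^{1/p-1/q}\,\cE_p(f)\qquad\text{for all }f:\Z_m^n\to X.
\]
The space $X$ has \emph{metric cotype} $q$ if, for some $\Gamma$, the number $m_q^{(q)}(X;n,\Gamma)$ is finite for all $n$. It has \emph{sharp metric cotype} $q$ if this number is $O(n^{1/q})$ for some $\Gamma$.
\end{definition}

A Banach space has metric cotype $q$ exactly when it has cotype $q$ \cite[Theorem 1.2]{MN}. For $X\neq\{0\}$ one always has
\begin{equation}\label{eq:lower}
m_q^{(p)}(X;n,\Gamma)\geq n^{1/q}/\Gamma
\end{equation}
by \cite[Lemma 2.3]{MN}. The applications to coarse and uniform embeddings need a matching upper bound, which led to the following question \cite[Section 8]{MN}.

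\begin{problem}[Mendel--Naor]\label{prob}
Let $X$ have cotype $q$, and let $1\leq p\leq q$. Is $m_q^{(p)}(X;n,\Gamma)=O(n^{1/q})$ for some $\Gamma$?
\end{problem}

The answer is positive for $K$-convex spaces \cite[Theorem 4.1]{MN}, and Giladi, Mendel, and Naor \cite{GMN} obtained the order $n^{1+1/q}$ in general. Cheng, Wang, and Xiang \cite{CWX} settled the case of $L_1$. Jiao, Luo, and Wu \cite{JLW} then settled the case $X=S_1$, $p=q=2$, by proving
\begin{equation}\label{eq:JLW}
\cL_2(f)\leq\big(3\sqrt{70}\,m+6\sqrt n\big)\cE_2(f)\qquad(f:\Z_m^n\to S_1,\ m\geq4).
\end{equation}
In the opposite direction, Cheng and Liu \cite{CL} have just constructed a space of finite cotype into which every separable metric space embeds coarsely. By \cite[Section 7]{MN}, that space has sharp metric cotype $q$ for no $q$. Problem \ref{prob} therefore has a negative answer in general, and the task is to find the classes of spaces for which the answer is positive.

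We prove that it is positive for two classes containing $S_1$. For a von Neumann algebra $\cM$, write $L_1(\cM)$ for its predual. No trace is assumed.

\begin{theorem}\label{thm:L1}
Let $\cM$ be a von Neumann algebra and $1\leq p<\infty$. For $n\geq1$, even $m\geq4$, and $f:\Z_m^n\to L_1(\cM)$,
\[
\cL_p(f)\leq\big(9m\,n^{(1/p-1/2)_+}+3n^{1/p}\big)\cE_p(f).
\]
For $p=2$ one has $\cL_2(f)\leq(6m+3\sqrt n)\,\cE_2(f)$.
\end{theorem}

\begin{theorem}\label{thm:ideal}
Let $X$ be a unitary ideal of cotype $q$. There is a constant $K$, depending only on $q$ and $C_q(X)$, such that for $1\leq p<\infty$, $n\geq1$, even $m$, and $f:\Z_m^n\to X$,
\[
\cL_p(f)\leq\big(Km\,n^{(1/p-1/q)_+}+10n^{1/p}\big)\cE_p(f).
\]
\end{theorem}

Thus cotype $q$ and sharp metric cotype $q$ are equivalent for unitary ideals. Examples that are not $K$-convex include the Lorentz ideals $S_{r,1}$ with $1<r<2$, which have cotype $2$ by \cite{GTJ}. By \cite[Corollary 7.2]{MN}, if $r>q$ then $\ell_r$ embeds neither coarsely nor uniformly into any unitary ideal of cotype $q$.

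Theorem \ref{thm:L1} comes from a martingale inequality, which is our main new tool. For ordinary conditional expectations, martingale cotype $2$ forces superreflexivity \cite{Pisier}, so it fails already in $\ell_1$. It becomes true in every $L_1(\cM)$ when the mean is replaced by a different barycenter.

\begin{theorem}\label{thm:bary}
Let $\cM$ be a von Neumann algebra. One can assign a point $b(\mu)\in L_1(\cM)$ to each finitely supported probability measure $\mu$ on $L_1(\cM)$ so that the following hold.
\begin{enumerate}[\rm(i)]
\item $\|b(\mu)-y\|\leq\frac32\int\|A-y\|\,d\mu(A)$ for all $y\in L_1(\cM)$. In particular, $b(\delta_y)=y$.
\item Let $\cF_0\subseteq\cdots\subseteq\cF_n$ be finite $\sigma$-algebras in a probability space. Let $A,A_0$ be $L_1(\cM)$-valued random variables with finite range, with $A_0$ measurable for $\cF_0$. Let $\mu_k$ be the conditional law of $A$ given $\cF_k$. Then, for $1\leq p<\infty$,
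\[
\Big(\sum_{k=1}^n\E\|b(\mu_k)-b(\mu_{k-1})\|^p\Big)^{1/p}\leq12\,n^{(1/p-1/2)_+}\big(\E\|A-A_0\|^p\big)^{1/p}.
\]
For $p=2$, the constant $12$ can be replaced by $8$.
\end{enumerate}
\end{theorem}

Since the filtration is arbitrary, Theorem \ref{thm:bary} also applies to Markov chains. Following Ball \cite{Ball} and Mendel and Naor \cite{MN13}, we say that $X$ has \emph{metric Markov cotype} $2$ with constant $N$ if the following holds. For every integer $t\geq1$, every finite stochastic matrix $P$ reversible for a probability vector $\pi$, and all points $x_i\in X$, there are points $y_i\in X$ with
\begin{equation}\label{eq:markov}
\sum_i\pi_i\|x_i-y_i\|^2+t\sum_{i,j}\pi_iP_{ij}\|y_i-y_j\|^2
\leq\frac{N^2}t\sum_{s=1}^t\sum_{i,j}\pi_i(P^s)_{ij}\|x_i-x_j\|^2.
\end{equation}
The \emph{Markov type} $2$ constant $M_2(Y)$ of a metric space $Y$ is the least $M$ such that $\sum\pi_i(P^t)_{ij}d(z_i,z_j)^2\leq M^2t\sum\pi_iP_{ij}d(z_i,z_j)^2$ for all such $t,P,\pi$ and all $z_i\in Y$.

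\begin{theorem}\label{thm:markov}
For every von Neumann algebra $\cM$, the space $L_1(\cM)$ has metric Markov cotype $2$ with constant $40$. If $M_2(Y)<\infty$, then every Lipschitz map $f$ from a subset of $Y$ into $L_1(\cM)$ has an extension $\widetilde f:Y\to L_1(\cM)$ with
\[
\|\widetilde f\|_{\Lip}\leq c\,M_2(Y)\|f\|_{\Lip},
\]
where $c$ is a universal constant.
\end{theorem}

This applies to Hilbert space, where $M_2=1$ \cite{Ball}, and to $L_r$ with $2<r<\infty$, where $M_2=O(\sqrt r)$ \cite{NPSS}. The commutative case was a long-standing problem of Ball. It was solved for $\ell_1$ in \cite{OAI}, with constant $12\sqrt{21}$, and a solution for $L_1$ by Mendel and Naor is announced in \cite{Naor}. The proof in \cite{OAI} rests on cut decompositions, which the trace norm does not admit. We know of no earlier result of this kind for $S_1$. We do not claim that any of our numerical constants is optimal.

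Let us outline the proofs and the origin of their ingredients. For a measure $\mu$ on self-adjoint matrices, we minimize
\[
Z\longmapsto\int\|Z-A\|_1\,d\mu(A)-\tfrac23\im\Tr Z
\]
over \emph{all} matrices $Z$, and let $b(\mu)$ be the self-adjoint part of a minimizer. The minimizer is a geometric quantile in the sense of Chaudhuri \cite{Ch}, taken in a purely imaginary direction. We show that the functional grows quadratically as the self-adjoint part of $Z$ moves away from $b(\mu)$. The reason is the estimate $\|\one+its\|\leq\sqrt{1+t^2}$ for self-adjoint contractions $s$. Perturbations of this type are familiar from Haagerup's proof of the noncommutative Grothendieck inequality \cite{Haa}. The passage from conditional barycenters to metric cotype follows Eskenazis, Mendel, and Naor \cite{EMN}. The passage to metric Markov cotype goes back to \cite{MN13}, and we use the stopped walk of \cite{OAI}.

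For Theorem \ref{thm:ideal} we keep the smoothing scheme of \cite{JLW}, including their three matrices operation and the density of \cite{CWX}. Their Hilbert--Schmidt orthogonality argument is specific to the trace norm. We replace it by Bessel's inequality in the operator order, followed by a Khintchine inequality. This controls random sums of the partial derivatives, so the cotype of the ideal can be applied with no loss in the exponent.

Section \ref{sec:prelim} lists the standard facts that we need. Section \ref{sec:bary} constructs the barycenter, and Section \ref{sec:mart} proves Theorem \ref{thm:bary}. Section \ref{sec:smooth} treats smoothing in unitary ideals. Theorems \ref{thm:L1} and \ref{thm:ideal} are proved in Section \ref{sec:cotype}, and Theorem \ref{thm:markov} in Section \ref{sec:markov}.

We write $t_+=\max\{t,0\}$, and $M_d$ for the complex $d\times d$ matrices. For a compact operator $T$, the numbers $s_1(T)\geq s_2(T)\geq\cdots$ are the eigenvalues of $|T|=(T^*T)^{1/2}$.

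\section{Preliminaries}\label{sec:prelim}

We regard $L_1(\cM)$ as the space of normal functionals on $\cM$. For $y\in L_1(\cM)$, put $y^*(a)=\overline{y(a^*)}$ and $y^h=(y+y^*)/2$. Let $L_1^h(\cM)=\{y:y=y^*\}$. Then
\begin{equation}\label{eq:herm}
\|y^h\|=\sup\{\re y(s):s=s^*\in\cM,\ \|s\|\leq1\}.
\end{equation}
The decomposition into normal and singular parts \cite[Theorem III.2.14]{Tak} gives a linear projection $\Pi$ of $\cM^*$ onto $L_1(\cM)$ with
\begin{equation}\label{eq:Lproj}
\|y\|=\|\Pi y\|+\|y-\Pi y\|\qquad(y\in\cM^*).
\end{equation}

We use the Hermitian dilation in the following form. Let $\mathcal N=\cM\otimes M_2$. Define real-linear maps $\iota:L_1(\cM)\to L_1^h(\mathcal N)$ and $\Theta:L_1^h(\mathcal N)\to L_1(\cM)$ by
\[
(\iota y)\big((a_{ij})\big)=\tfrac12\big(y(a_{12})+y^*(a_{21})\big),\qquad(\Theta\varphi)(a)=2\varphi(a\otimes e_{12}).
\]
Since $\re(\Theta\varphi)(a)=\varphi(a\otimes e_{12}+a^*\otimes e_{21})\leq\|\varphi\|\|a\|$, we have
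\begin{equation}\label{eq:dilation}
\|\iota\|\leq1,\qquad\|\Theta\|\leq1,\qquad\Theta\iota=\mathrm{id}.
\end{equation}

Next let $\|\cdot\|_E$ be a norm on finitely supported real sequences that is invariant under permutations and changes of sign. The associated \emph{unitary ideal} $X$ consists of the compact operators $T$ on $\ell_2$ with
\[
\|T\|=\sup_N\|(s_1(T),\ldots,s_N(T),0,\ldots)\|_E<\infty.
\]
This norm is unitarily invariant on $M_d\subseteq X$. For $S,T,H\in M_d$ it satisfies $\|T^*\|=\|T\|$ and
\begin{equation}\label{eq:ui}
\|T^*T\|=\|TT^*\|,\quad\|H^*TH\|\leq\|H\|_\infty^2\|T\|,\quad\|ST\|^2\leq\|S^*S\|\,\|T^*T\|,
\end{equation}
where $\|\cdot\|_\infty$ is the operator norm; see \cite[Chapter IV]{Bhatia}.

Suppose that $X$ has cotype $q$, and fix $r=\lfloor q\rfloor+1$. Testing cotype on disjointly supported diagonal matrices gives a lower $q$-estimate for $E$. Hence $E$ is $r$-concave \cite[Theorem 1.f.7]{LT}. That is, there is $\Lambda$, depending only on $q$ and $C_q(X)$, such that
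\begin{equation}\label{eq:concave}
\big(\E\|v\|_E^r\big)^{1/r}\leq\Lambda\big\|(\E|v|^r)^{1/r}\big\|_E
\end{equation}
for every random vector $v\in\R^d$ with finite range. The operations on the right are coordinatewise.

Finally, we need Lust-Piquard's Khintchine inequality \cite{LP} in $S_{2r}$. There is $\beta=\beta(r)$ such that, for $Y_j\in M_d$ and $G=\sum_j\delta_jY_j$,
\begin{equation}\label{eq:khin}
\E\Tr\big[(G^*G)^r\big]\leq\beta^r\max\Big\{\Tr\Big[\Big(\sum_jY_j^*Y_j\Big)^r\Big],\ \Tr\Big[\Big(\sum_jY_jY_j^*\Big)^r\Big]\Big\}.
\end{equation}

\section{The barycenter operation}\label{sec:bary}

Set $\theta=2/3$, and define
\[
\rho(y)=\|y\|-\theta\im y(\one)\qquad(y\in\cM^*).
\]
The function $\rho$ is subadditive and satisfies $\rho(y)\geq\|y\|/3$. On $L_1^h(\cM)$ it equals the norm. For a finitely supported probability measure $\mu$ on $L_1^h(\cM)$, put
\[
D_\mu(Z)=\int\|Z-A\|\,d\mu(A),\qquad J_\mu(Z)=\int\rho(Z-A)\,d\mu(A)=D_\mu(Z)-\theta\im Z(\one).
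\]

\begin{lemma}
The function $J_\mu$ attains its minimum over $L_1(\cM)$.
\end{lemma}

\begin{proof}
On $\cM^*$, the function $J_\mu$ is weak$^*$ lower semicontinuous and has bounded sublevel sets. So it has a minimizer $Z\in\cM^*$. By \eqref{eq:Lproj},
\[
J_\mu(Z)=J_\mu(\Pi Z)+\rho(Z-\Pi Z)\geq J_\mu(\Pi Z).
\]
Thus $\Pi Z\in L_1(\cM)$ is a minimizer too.
\end{proof}

For each $\mu$, fix one minimizer $Z_\mu\in L_1(\cM)$, and define
\[
b(\mu)=(Z_\mu)^h.
\]
Uniqueness of the minimizer will not be needed. The next lemma is the central estimate.

\begin{lemma}\label{lem:growth}
Let $Y\in L_1(\cM)$ and $\Delta=J_\mu(Y)-J_\mu(Z_\mu)$. Then
\begin{equation}\label{eq:pyth}
\theta^2\|Y^h-b(\mu)\|^2+\big(D_\mu(Y)-\Delta\big)^2\leq D_\mu(Y)^2.
\end{equation}
Consequently,
\begin{equation}\label{eq:growth}
\|Y^h-b(\mu)\|\leq\tfrac32D_\mu(Y),\qquad\|Y^h-b(\mu)\|^2\leq\tfrac92D_\mu(Y)\,\Delta.
\end{equation}
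\end{lemma}

\begin{proof}
Write $Z=Z_\mu$ and $\mu=\sum_a\lambda_a\delta_{A_a}$ with $\lambda_a>0$. Every continuous real-linear functional on $L_1(\cM)$ has the form $y\mapsto\re y(u)$ for a unique $u\in\cM$, and its norm is $\|u\|$.

Since $Z$ minimizes $J_\mu$, the functional $y\mapsto\theta\im y(\one)=\re y(-i\theta\one)$ is a subgradient of $D_\mu$ at $Z$. The subdifferential of a finite sum of continuous convex functions is the sum of their subdifferentials. Hence there are $u_a\in\cM$ with
\begin{equation}\label{eq:EL}
\|u_a\|\leq1,\qquad\re(Z-A_a)(u_a)=\|Z-A_a\|,\qquad\sum_a\lambda_au_a=-i\theta\one.
\end{equation}

Fix $s=s^*\in\cM$ with $\|s\|\leq1$. For $t\in\R$, let $w_t=(\cos t)\one+i(\sin t)s$. Then $w_t^*w_t\leq\one$, so $\|u_aw_t\|\leq1$. Therefore
\[
\|Z-A_a\|\geq\re(Z-A_a)(u_aw_t)=\cos t\,\|Z-A_a\|+\sin t\,\re(Z-A_a)(iu_as).
\]
Equality holds at $t=0$, so the derivative of the right side vanishes there. Thus $\re(Z-A_a)(iu_as)=0$, and
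\begin{equation}\label{eq:rotate}
\re(Z-A_a)(u_aw_t)=\cos t\,\|Z-A_a\|\qquad(t\in\R).
\end{equation}

Put $y=Y-Z$, and test $Y-A_a=(Z-A_a)+y$ against the same contractions $u_aw_t$. By \eqref{eq:EL} and \eqref{eq:rotate},
\begin{align*}
D_\mu(Y)&\geq\sum_a\lambda_a\re(Y-A_a)(u_aw_t)\\
&=\cos t\,D_\mu(Z)+\re y(-i\theta w_t)\\
&=\cos t\,\big(D_\mu(Z)+\theta\im y(\one)\big)+\theta\sin t\,\re y(s).
\end{align*}
By the definition of $\Delta$, the coefficient of $\cos t$ equals $D_\mu(Y)-\Delta$. Maximizing over $t$ gives
\[
D_\mu(Y)^2\geq\big(D_\mu(Y)-\Delta\big)^2+\theta^2\big(\re y(s)\big)^2.
\]
The supremum over $s$ yields \eqref{eq:pyth}, by \eqref{eq:herm}. In particular, $\theta^2\|Y^h-b(\mu)\|^2$ is at most $D_\mu(Y)^2$ and at most $2D_\mu(Y)\Delta$. This is \eqref{eq:growth}.
\end{proof}

\section{Conditional barycenters}\label{sec:mart}

We now sum the second estimate of \eqref{eq:growth} along a filtration. The excesses $\Delta$ telescope in expectation, and the factors $D_\mu$ are controlled by a scalar maximal function.

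\begin{proof}[Proof of Theorem \ref{thm:bary}]
It is enough to prove the theorem with $L_1^h(\cM)$ in place of $L_1(\cM)$, for every $\cM$. Indeed, by \eqref{eq:dilation}, the map $\mu\mapsto\Theta b(\iota_\#\mu)$ then has both properties on $L_1(\cM)$, with the same constants. Here $\iota_\#\mu$ is the image measure. On $L_1^h(\cM)$, assertion (i) is the first estimate of \eqref{eq:growth}. We prove (ii).

{\bf Step I. Pointwise estimates.} Write $\E_k=\E[\,\cdot\mid\cF_k]$, $Z_k=Z_{\mu_k}$, and $b_k=b(\mu_k)$. Put $\sigma^p=\E\|A-A_0\|^p$ and
\[
R_k=\E_k\|A-A_0\|,\qquad R_k^*=\max_{0\leq l\leq k}R_l,\qquad V_k=J_{\mu_k}(Z_k)=\E_k\rho(Z_k-A).
\]
For $k\geq1$, put
\[
U_k=J_{\mu_k}(Z_{k-1})=\E_k\rho(Z_{k-1}-A),\qquad D_k=\E_k\|Z_{k-1}-A\|,\qquad\Delta_k=U_k-V_k,
\]
and let $\Delta_0=0$. Minimality of $Z_k$ gives $\Delta_k\geq0$ and $0\leq V_k\leq J_{\mu_k}(A_0)=R_k$.

We insert $A$ between $Z_{k-1}$ and $A_0$ and apply $\E_{k-1}$. This gives
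\begin{align*}
\rho(Z_{k-1}-A_0)&\leq V_{k-1}+R_{k-1}\leq2R_{k-1},\\
\|Z_{k-1}-A_0\|&\leq3V_{k-1}+R_{k-1}\leq4R_{k-1}.
\end{align*}
Therefore
\begin{equation}\label{eq:UD}
U_k\leq2R_{k-1}+R_k,\qquad D_k\leq4R_{k-1}+R_k.
\end{equation}
Lemma \ref{lem:growth} with $\mu=\mu_k$ and $Y=Z_{k-1}$, and assertion (i) with $y=A_0$, give respectively
\begin{equation}\label{eq:step}
\|b_k-b_{k-1}\|^2\leq\tfrac92D_k\Delta_k,\qquad\|b_k-b_{k-1}\|\leq3R_k^*.
\end{equation}

{\bf Step II. Weighted sums of the excesses.} Since $\E_{k-1}U_k=V_{k-1}$, we have $\E_l\sum_{k>l}\Delta_k=V_l-\E_lV_n\leq V_l$. Hence
\begin{equation}\label{eq:tails}
\E_l\sum_{k>l}\Delta_k\leq R_l\quad(l\geq0),\qquad\E_l\sum_{k\geq l}\Delta_k\leq U_l\quad(l\geq1).
\end{equation}
Let $w_{-1}=0$ and $w_k=(R_k^*)^{p-1}$ for $k\geq0$, read as $w_k=1$ if $p=1$. The increments $w_l-w_{l-1}$ are nonnegative and $\cF_l$-measurable, and $(R_l)$ is a martingale. By the inequalities of H\"older and Doob,
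\[
\E\sum_{l=0}^n(w_l-w_{l-1})R_l=\E[w_nR_n]\leq\kappa_p\sigma^p,
\]
where $\kappa_p=(p/(p-1))^{p-1}$ and $\kappa_1=1$. Note that $\kappa_p\leq2$ for $p\leq2$, and $\kappa_p\leq2^{p-1}$ for $p\geq2$.

We sum by parts, as in the classical Garsia--Neveu lemma. By \eqref{eq:tails},
\begin{align}
\E\sum_{k=1}^nw_{k-1}\Delta_k&=\E\sum_{l=0}^n(w_l-w_{l-1})\sum_{k>l}\Delta_k\leq\kappa_p\sigma^p,\label{eq:w1}\\
\E\sum_{k=1}^nw_k\Delta_k&=\E\sum_{l=0}^n(w_l-w_{l-1})\sum_{k\geq l}\Delta_k\leq3\kappa_p\sigma^p.\label{eq:w2}
\end{align}
In \eqref{eq:w2}, the term $l=0$ is covered by the first bound of \eqref{eq:tails}, since $\Delta_0=0$. For $l\geq1$, the inequality $w_l>w_{l-1}$ forces $R_l>R_{l-1}$, and then $U_l\leq3R_l$ by \eqref{eq:UD}.

{\bf Step III. Conclusion.} Let $\Sigma=\sum_k\E\|b_k-b_{k-1}\|^p$. If $p=2$, then $D_k\leq4w_{k-1}+w_k$. So \eqref{eq:step}, \eqref{eq:w1}, and \eqref{eq:w2} give
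\[
\Sigma\leq\tfrac92(4\cdot2+6)\sigma^2=63\sigma^2\leq8^2\sigma^2.
\]
If $1\leq p<2$, we use $D_k\leq5R_k^*$ and $\E D_k^p\leq5^p\sigma^p$, both of which follow from \eqref{eq:UD}. By H\"older's inequality and \eqref{eq:w2},
\begin{align*}
\Sigma&\leq(\tfrac92)^{p/2}\Big(\E\sum_kD_k^{p-1}\Delta_k\Big)^{p/2}\Big(\E\sum_kD_k^p\Big)^{1-p/2}\\
&\leq(\tfrac92)^{p/2}(6\cdot5^{p-1}\sigma^p)^{p/2}(5^pn\sigma^p)^{1-p/2}
=135^{p/2}n^{1-p/2}\sigma^p,
\end{align*}
and $135<12^2$. If $p>2$, the two estimates in \eqref{eq:step} give
\[
\|b_k-b_{k-1}\|^p\leq(3R_k^*)^{p-2}\cdot\tfrac{45}2R_k^*\Delta_k=\tfrac52\,3^pw_k\Delta_k.
\]
Hence $\Sigma\leq\frac{15}4\,6^p\sigma^p\leq12^p\sigma^p$ by \eqref{eq:w2}.
\end{proof}

\section{The differentiable approximation in unitary ideals}\label{sec:smooth}

In this section $M_d$ carries the norm of a unitary ideal $X$ of cotype $q$, and $r,\Lambda,\beta$ are as in Section \ref{sec:prelim}. The first lemma is a version of the Khintchine inequality of Lust-Piquard and Xu \cite{LPX}. We include a proof to make the dependence of the constant clear.

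\begin{lemma}\label{lem:khin}
Let $Y_1,\ldots,Y_n\in M_d$, $G=\sum_j\delta_jY_j$, and $S=\sum_j(Y_j^*Y_j+Y_jY_j^*)$. Then
\[
\big(\E\|G^*G\|^r\big)^{1/r}\leq2\beta\Lambda^2\|S\|.
\]
\end{lemma}

\begin{proof}
We first show that, for nonincreasing $v,w\in[0,\infty)^d$,
\begin{equation}\label{eq:tailmaj}
\sum_{i>k}v_i^r\leq\sum_{i>k}w_i^r\quad(0\leq k<d)\qquad\Longrightarrow\qquad\|v\|_E\leq\Lambda\|w\|_E.
\end{equation}
By increasing $v_1$, we may assume that equality holds for $k=0$. Then $(w_i^r)$ is majorized by $(v_i^r)$, so it is a convex combination of permutations of $(v_i^r)$ \cite[Chapter II]{Bhatia}. Now apply \eqref{eq:concave} to the corresponding random permutation of $v$.

Let $a_i=(\E s_i(G)^{2r})^{1/r}$ for $i\leq d$, and $a_i=0$ for $i>d$. By \eqref{eq:concave},
\[
\big(\E\|G^*G\|^r\big)^{1/r}\leq\Lambda\|a\|_E.
\]
Fix $0\leq k<d$. Choose an orthonormal eigenbasis of $S$ with decreasing eigenvalues, and let $Q$ project onto the span of the last $d-k$ vectors. The matrix $G-QGQ$ has rank at most $2k$, so $s_{i+2k}(G)\leq s_i(QGQ)$. Both $\sum_j(QY_jQ)^*(QY_jQ)$ and $\sum_j(QY_jQ)(QY_jQ)^*$ are at most $QSQ$. Applying \eqref{eq:khin} to $QGQ$ therefore gives
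\[
\sum_{i>k}a_{2i-1}^r\leq\sum_{i>2k}a_i^r\leq\beta^r\Tr\big[(QSQ)^r\big]=\beta^r\sum_{i>k}s_i(S)^r.
\]
By \eqref{eq:tailmaj}, $\|(a_{2i-1})_i\|_E\leq\beta\Lambda\|S\|$. Since $a$ is nonincreasing, $\|a\|_E\leq2\|(a_{2i-1})_i\|_E$, and the lemma follows.
\end{proof}

Put $L=2C_q(X)\Lambda\sqrt\beta$.

\begin{lemma}\label{lem:bessel}
Let $V$ be a bounded random matrix in $M_d$. Let $\xi_1,\ldots,\xi_n$ be real random variables on the same space with $\E\xi_i\xi_j=\kappa^2\one_{\{i=j\}}$, where $\kappa>0$. Then, for every $c\in M_d$,
\[
\Big(\sum_{j=1}^n\big\|\E[\xi_jV]\,c\big\|^q\Big)^{1/q}\leq L\kappa\,\|c^*c\|^{1/2}\big(\E\|V^*V\|\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $Y_j=\E[\xi_jV]$ and $V_0=V-\kappa^{-2}\sum_j\xi_jY_j$. Expanding $\E V_0^*V_0\geq0$ and $\E V_0V_0^*\geq0$ gives the operator inequalities
\[
\sum_jY_j^*Y_j\leq\kappa^2\E V^*V,\qquad\sum_jY_jY_j^*\leq\kappa^2\E VV^*.
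\]
With $G,S$ as in Lemma \ref{lem:khin}, it follows that $\|S\|\leq2\kappa^2\E\|V^*V\|$. By cotype, \eqref{eq:ui}, and $q/2\leq r$,
\[
\Big(\sum_j\|Y_jc\|^q\Big)^{1/q}\leq C_q(X)\big(\E\|Gc\|^q\big)^{1/q}\leq C_q(X)\|c^*c\|^{1/2}\big(\E\|G^*G\|^r\big)^{1/(2r)}.
\]
Lemma \ref{lem:khin} completes the proof.
\end{proof}

We next recall the three matrices operation of \cite[Section 3]{JLW}, in a variant that does not require self-adjointness. For $A,B,C\in M_d$, let
\[
D=|A-B|+|B-C|+|C-A|.
\]
Let $D^\dagger$ be the Moore--Penrose inverse of $D$, and $P_0$ the orthogonal projection onto $\ker D$. Define
\[
\Phi(A,B,C)=AP_0+AD^\dagger|B-C|+BD^\dagger|C-A|+CD^\dagger|A-B|.
\]

\begin{lemma}\label{lem:three}
The mapping $\Phi$ is symmetric in its arguments. Write $A-B=ua^2$ and $C-B=vc^2$, where $u,v$ are unitary, $a=|A-B|^{1/2}$, and $c=|C-B|^{1/2}$. Then $V=a^2D^\dagger c$ satisfies
\begin{equation}\label{eq:factor}
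\Phi(A,B,C)=B+uVc+v(Vc)^*,\qquad\|V^*V\|\leq\|A-B\|.
\end{equation}
In particular, $\|\Phi(A,B,C)-B\|\leq\|A-B\|+\|C-B\|$.
\end{lemma}

\begin{proof}
The matrices $A,B,C$ agree on $\ker D$, so $AP_0=BP_0=CP_0$. This gives the symmetry. Subtracting $B=BP_0+BD^\dagger D$, we get
\[
\Phi(A,B,C)-B=(A-B)D^\dagger c^2+(C-B)D^\dagger a^2=uVc+v(Vc)^*.
\]
Since $a^2\leq D$ and $c^2\leq D$, the matrices $a(D^\dagger)^{1/2}$ and $(D^\dagger)^{1/2}c$ are contractions. So is their product $H=aD^\dagger c$. As $V^*V=H^*a^2H$, the bound in \eqref{eq:factor} follows from \eqref{eq:ui}. Finally, \eqref{eq:ui} gives $2\|Vc\|\leq2\|A-B\|^{1/2}\|C-B\|^{1/2}\leq\|A-B\|+\|C-B\|$.
\end{proof}

We use the density $\psi(t)=84|t|^5(1-|t|)_+^2$ of \cite{CWX}; see also \cite[Lemma 5.1]{JLW}. It is even and belongs to $C_c^1(\R)$. Integrating polynomials gives
\[
\int\psi=1,\qquad\int|t|\psi(t)\,dt=\frac23,\qquad\int_{\{\psi>0\}}\frac{(\psi')^2}\psi=168\int_0^1t^3(5-7t)^2\,dt=70.
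\]
Let $W\in\R^n$ have independent coordinates with density $\psi$, and let $\xi_j=-\psi'(W_j)/\psi(W_j)$. Then $\E\xi_j=0$ and $\E\xi_i\xi_j=70\cdot\one_{\{i=j\}}$. Let $U$ be uniform on $[0,1)^n$ and independent of $W$. Then $\lfloor U_j+W_j\rfloor$ takes each of the values $\pm1$ with probability $\frac12\E|W_j|=\frac13$. With the floor taken coordinatewise, this shows that
\begin{equation}\label{eq:round}
\lfloor U+W\rfloor\text{ is uniform on }\{-1,0,1\}^n.
\end{equation}

\begin{proposition}\label{prop:smooth}
Let $F:\R^n\to M_d$ be measurable with finite range, and let $W',W''$ be independent copies of $W$. Put
\[
g(z)=\E\,\Phi\big(F(z+W),F(z+W'),F(z+W'')\big),\qquad\omega(z)=\E\|F(z+W)-F(z)\|.
\]
Then $g$ is of class $C^1$, and for every $z$,
\[
\|g(z)-F(z)\|\leq5\,\omega(z),\qquad\Big(\sum_{j=1}^n\|\partial_jg(z)\|^q\Big)^{1/q}\leq12\sqrt{70}\,L\,\omega(z).
\]
\end{proposition}

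\begin{proof}
Write $A,B,C$ for $F(z+W),F(z+W'),F(z+W'')$. Both $\E\|A-B\|$ and $\E\|C-B\|$ are at most $2\omega(z)$, and $\E\|B-F(z)\|=\omega(z)$. So the first estimate follows from Lemma \ref{lem:three}.

For $T$ in the range of $F$, let $p_T(z)=\PP(F(z+W)=T)$. This is the convolution of an indicator with a $C_c^1$ density. Hence it is of class $C^1$. Since $\psi'$ vanishes wherever $\psi$ does, $\partial_jp_T(z)=\E[\xi_j\one_{\{A=T\}}]$. The function $g$ is the finite sum $\sum p_Tp_{T'}p_{T''}\Phi(T,T',T'')$. So $g$ is of class $C^1$, and the symmetry of $\Phi$ gives
\[
\partial_jg(z)=3\,\E[\xi_j\Phi(A,B,C)].
\]

Now condition on $B$ and $C$. This fixes $c$ and $v$ in \eqref{eq:factor}, while $u$ and $V$ depend on $A$. Since $\E\xi_j=0$,
\[
\E_W[\xi_j\Phi(A,B,C)]=\E_W[\xi_juV]\,c+v\big(\E_W[\xi_jV]\,c\big)^*.
\]
Apply Lemma \ref{lem:bessel} to $uV$ and to $V$, noting that $(uV)^*(uV)=V^*V$. We obtain
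\begin{align*}
\Big(\sum_j\big\|\E_W[\xi_j\Phi(A,B,C)]\big\|^q\Big)^{1/q}&\leq2\sqrt{70}\,L\,\|C-B\|^{1/2}\big(\E_W\|A-B\|\big)^{1/2}\\
&\leq\sqrt{70}\,L\big(\|C-B\|+\E_W\|A-B\|\big).
\end{align*}
The average of the right side over $B,C$ is at most $4\sqrt{70}\,L\,\omega(z)$. Minkowski's inequality now gives the second estimate.
\end{proof}

\section{Metric cotype at the optimal scale}\label{sec:cotype}

Throughout this section, $\|h\|_{L_p}=(\E\|h\|^p)^{1/p}$ for a vector-valued function $h$ on a probability space.

\begin{proof}[Proof of Theorem \ref{thm:L1}]
{\bf Step I. The barycenters.} Let $(x,\varepsilon)$ be uniform on $\Z_m^n\times\{-1,0,1\}^n$. We apply Theorem \ref{thm:bary} with
\[
A=f(x+\varepsilon),\qquad A_0=f(x),\qquad\cF_j=\sigma(x,\varepsilon_1,\ldots,\varepsilon_j).
\]
For $y\in\Z_m^n$, let $g_j(y)$ be the barycenter $b$ of the law of $f(y+\sum_{i>j}\varepsilon_ie_i)$. Then $b(\mu_j)=g_j(x^{(j)})$, where $x^{(j)}=x+\sum_{i\leq j}\varepsilon_ie_i$. Put $d_j=\|b(\mu_j)-b(\mu_{j-1})\|_{L_p}$. Theorem \ref{thm:bary} and Jensen's inequality give
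\begin{equation}\label{eq:two}
\|g_j(x^{(j)})-f(x)\|_{L_p}\leq\tfrac32\cE_p(f),\qquad\Big(\sum_{j=1}^nd_j^p\Big)^{1/p}\leq12\,n^{(1/p-1/2)_+}\cE_p(f),
\end{equation}
with $8$ in place of $12$ if $p=2$.

{\bf Step II. Long increments of $g_j$.} Fix $j\geq1$. For $\eta\in\{-1,0,1\}$ and $l\geq0$, put
\[
\alpha_\eta=\|g_j(\cdot+\eta e_j)-g_{j-1}\|_{L_p},\qquad\tau(l)=\|g_j(\cdot+le_j)-g_j\|_{L_p}.
\]
The point $x^{(j-1)}$ is uniform and independent of $\varepsilon_j$. Hence $d_j^p=\frac13\sum_\eta\alpha_\eta^p$, and so $\sum_\eta\alpha_\eta\leq3d_j$. By translation invariance, $\tau$ is subadditive and
\[
\tau(2)\leq\alpha_1+\alpha_{-1},\qquad\tau(1)\leq\alpha_0+\min\{\alpha_1,\alpha_{-1}\}.
\]
Thus $\tau(l)\leq\alpha_0+\frac l2(\alpha_1+\alpha_{-1})$ for every $l$. Since $m\geq4$, we conclude that $\tau(m/2)\leq\frac34md_j$.

{\bf Step III. Long increments of $f$.} The first estimate in \eqref{eq:two} is unchanged when $x$ is replaced by $x+\frac m2e_j$. The triangle inequality therefore gives
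\[
\|f(\cdot+\tfrac m2e_j)-f\|_{L_p}\leq\tau(m/2)+3\cE_p(f)\leq\tfrac34md_j+3\cE_p(f).
\]
Take the $\ell_p$ norm in $j$, and use the second estimate in \eqref{eq:two}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ideal}]
{\bf Step I. Matrices.} Suppose that $f$ takes values in $M_d$. Apply Proposition \ref{prop:smooth} to $F(z)=f(\lfloor z\rfloor\bmod m)$. The functions $F,g,\omega$ are periodic, and we take their $L_p$ norms on $(\R/m\Z)^n$ with normalized measure. A uniform point of this torus can be written as $x+U$. So \eqref{eq:round} and Jensen's inequality give $\|\omega\|_{L_p}\leq\cE_p(f)$. Since $m/2$ is an integer,
\begin{align*}
\big(\E_x\|f(x+\tfrac m2e_j)-f(x)\|^p\big)^{1/p}&=\|F(\cdot+\tfrac m2e_j)-F\|_{L_p}\\
&\leq2\|F-g\|_{L_p}+\|g(\cdot+\tfrac m2e_j)-g\|_{L_p}\\
&\leq10\,\cE_p(f)+\tfrac m2\|\partial_jg\|_{L_p}.
\end{align*}
Comparing the $\ell_p^n$ and $\ell_q^n$ norms at each $z$, and then integrating, we get
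\[
\Big(\sum_j\|\partial_jg\|_{L_p}^p\Big)^{1/p}\leq12\sqrt{70}\,L\,n^{(1/p-1/q)_+}\cE_p(f).
\]
This proves the inequality with $K=6\sqrt{70}\,L$, which does not depend on $d$.

{\bf Step II. Compact operators.} Let $Q_d$ be the projection onto the first $d$ coordinates of $\ell_2$, and let $T\in X$. Then $s_i(Q_dTQ_d)\leq s_i(T)$. Moreover $s_i(Q_dTQ_d)\to s_i(T)$ for each $i$, because $Q_dTQ_d\to T$ in operator norm. By the definition of the norm of $X$, it follows that $\|Q_dTQ_d\|\to\|T\|$. Apply Step I to $Q_df(\cdot)Q_d$, and let $d\to\infty$.
\end{proof}

The two theorems determine the order of the scaling parameter for all $p$ and $q$ in Problem \ref{prob}.

\begin{corollary}
Let $X\neq\{0\}$ be a unitary ideal of cotype $q$, and let $\Gamma=K+10$. Alternatively, let $X=L_1(\cM)\neq\{0\}$, $2\leq q<\infty$, and $\Gamma=12$. Then, for $1\leq p\leq q$ and $n\geq1$,
\[
n^{1/q}/\Gamma\leq m_q^{(p)}(X;n,\Gamma)\leq4n^{1/q}.
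\]
For $X=L_1(\cM)$ and $p=q=2$, one can take $\Gamma=9$.
\end{corollary}

\begin{proof}
The lower bound is \eqref{eq:lower}. Let $m$ be the least even integer with $m\geq\max\{4,n^{1/q}\}$. Then $m\leq4n^{1/q}$ and $n^{1/p}\leq mn^{1/p-1/q}$. Also $(1/p-1/2)_+\leq1/p-1/q$. The upper bound now follows from Theorems \ref{thm:L1} and \ref{thm:ideal}.
\end{proof}

\section{Metric Markov cotype and Lipschitz extension}\label{sec:markov}

Steps I and II below follow \cite{OAI}, with Theorem \ref{thm:bary} in place of the estimate for cuts used there. For Step II see also \cite[Section 7]{MN13}.

\begin{proof}[Proof of Theorem \ref{thm:markov}]
{\bf Step I. The stopped chain.} Fix $t,P,\pi$, and points $x_i\in L_1(\cM)$. Let $(I_k)_{k\geq0}$ be the stationary chain with transition matrix $P$ and initial law $\pi$. Let $T$ be independent of it, with
\[
\PP(T=k)=(1-\lambda)\lambda^k\quad(k\geq0),\qquad\lambda=\frac t{t+1}.
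\]
Then $\E T=t$ and $\E T^2=2t^2+t$. Define
\[
\nu_i=\sum_{k\geq0}\PP(T=k)\sum_j(P^k)_{ij}\,\delta_{x_j},\qquad y_i=b(\nu_i).
\]
We apply Theorem \ref{thm:bary} with $p=2$ and
\[
A=x_{I_T},\qquad A_0=x_{I_0},\qquad\cF_k=\sigma(I_0,\ldots,I_k,\min\{T,k\}).
\]
On $\{T<k\}$ we have $\mu_k=\delta_A$. On $\{T\geq k\}$ we have $\mu_k=\nu_{I_k}$, by the Markov property and the lack of memory of $T$. Therefore
\[
b(\mu_{k+1})-b(\mu_k)=\one_{\{T=k\}}(x_{I_k}-y_{I_k})+\one_{\{T>k\}}(y_{I_{k+1}}-y_{I_k}).
\]
Since $\sum_k\PP(T=k)=1$ and $\sum_k\PP(T>k)=t$, the sum $\sum_{k\geq0}\E\|b(\mu_{k+1})-b(\mu_k)\|^2$ equals the left side of \eqref{eq:markov}. By Theorem \ref{thm:bary}, each of its partial sums is at most $64\,\E\|x_{I_T}-x_{I_0}\|^2$.

{\bf Step II. Comparison of the time averages.} Put
\[
\phi(s)=\big(\E\|x_{I_s}-x_{I_0}\|^2\big)^{1/2},\qquad\sigma^2=\frac1t\sum_{s=1}^t\phi(s)^2.
\]
By stationarity, $\phi$ is subadditive. Averaging $\phi(t)\leq\phi(s)+\phi(t-s)$ over $1\leq s\leq t$ gives $\phi(t)\leq2\sigma$.

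Write $T=tT_1+T_2$ with integers $T_1\geq0$ and $0\leq T_2<t$. Then $\E T_1^2\leq\E T^2/t^2\leq3$. Since $\lambda^t\leq1/2$,
\[
\PP(T_2=s)=\frac{(1-\lambda)\lambda^s}{1-\lambda^t}\leq\frac2t\qquad(0\leq s<t),
\]
so $\E\phi(T_2)^2\leq2\sigma^2$. From $\phi(T)\leq T_1\phi(t)+\phi(T_2)$ we obtain
\[
\E\|x_{I_T}-x_{I_0}\|^2=\E\phi(T)^2\leq(2\sqrt3+\sqrt2)^2\sigma^2\leq25\sigma^2.
\]
Together with Step I, this proves \eqref{eq:markov} with $N=40$.

{\bf Step III. Extension.} We use Ball's extension theorem \cite{Ball} in the form of \cite[Corollary 1.13]{MN13}. It states that if a dual Banach space has metric Markov cotype $2$ with constant $N$, then Lipschitz maps into it from subsets of $Y$ extend to $Y$, and the Lipschitz constant grows by at most a universal multiple of $NM_2(Y)$.

The space $\cM^*$ is a dual space. It is also the predual of the von Neumann algebra $\cM^{**}$, so it satisfies \eqref{eq:markov} with $N=40$. We extend $f$ as a map into $\cM^*$, and compose the extension with the contractive projection $\Pi$ of \eqref{eq:Lproj}.
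\end{proof}

\end{document}
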